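\documentclass[letterpaper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Roman{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}{Question}

\newcommand{\F}{\mathbb F_2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Quasi-isometry, commensurability, and undecidability in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two hyperbolic groups are quasi-isometric, whether their boundaries are homeomorphic, or whether they are commensurable. This remains true when one of the two groups is fixed. The groups may be taken torsion-free, one-ended, two-dimensional, and undistorted in a single right-angled Coxeter group. We also obtain a hyperbolic group whose quasi-isometry class is not recursively enumerable.

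The proof uses right-angled Coxeter groups to turn a suitable infinite periodic graph into a hyperbolic group, in such a way that the graph can be recovered from the topology of the boundary.
\end{abstract}

\maketitle

\section*{Introduction}

Hyperbolic groups were introduced by Gromov~\cite{Gro87}, who also proposed classifying finitely generated groups up to quasi-isometry~\cite{Gro93}. For hyperbolic groups, quasi-isometry lies between two other relations. Groups which are \emph{commensurable}, meaning that they have isomorphic finite-index subgroups, are quasi-isometric. Quasi-isometric hyperbolic groups, in turn, have homeomorphic Gromov boundaries. One would like to recognize each of these relations from presentations of the groups.

Much of the work on quasi-isometric classification is effective. Behrstock--Hagen--Sisto~\cite{BHS} showed that a right-angled Coxeter group is either thick, in the sense of~\cite{BDM}, or hyperbolic relative to thick parabolic subgroups. They gave a polynomial-time algorithm telling the two cases apart, and put this forward as a tool for classification. Levcovitz~\cite{Lev} then computed the divergence and the order of thickness from the defining graph; see~\cite{DNST} for general Coxeter groups.

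These invariants do not distinguish between one-ended hyperbolic groups, but for hyperbolic groups there are other algorithms. The isomorphism problem is solvable, by Sela~\cite{Sela} and Dahmani--Guirardel~\cite{DG}. Barrett~\cite{Bar} showed how to compute Bowditch's JSJ decomposition~\cite{Bow}. Cashen--Martin~\cite{CMar} used that decomposition to reduce the comparison of boundaries, and under further hypotheses the comparison of quasi-isometry types, to relative questions about the vertex groups. For a class of hyperbolic right-angled Coxeter groups, Dani--Thomas~\cite{DT} proved that quasi-isometry is decidable. We show that no such procedure exists for hyperbolic groups in general.

\begin{thmi}[The quasi-isometry problem is unsolvable]\label{thmi:main}
There is a hyperbolic group $G$ for which none of the following questions can be decided by an algorithm whose input is a finite presentation of a hyperbolic group $G'$:
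\begin{enumerate}
\item Is $G'$ quasi-isometric to $G$?
\item Is $\partial G'$ homeomorphic to $\partial G$?
\item Is $G'$ commensurable with $G$?
\end{enumerate}
\end{thmi}

To our knowledge all three problems were open, even with both groups as input. For arbitrary finitely presented groups, the unsolvability of the first and third follows from the Adian--Rabin theorem, but that theorem says nothing once the input is promised to be hyperbolic. A class of finitely presented groups with solvable isomorphism problem and unsolvable commensurability problem was constructed by Arzhantseva--Lafont--Minasyan~\cite{ALM}; by Theorem~\ref{thmi:main}, the hyperbolic groups form such a class.

One sequence of groups accounts for all three assertions. Throughout the paper we fix disjoint recursively enumerable sets $\cA,\cB\subset\mathbb N$ which are \emph{recursively inseparable}: no recursive set contains $\cA$ and misses $\cB$.

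\begin{thmi}[Inseparability]\label{thmi:sequence}
There are a hyperbolic group $G$ and a computable sequence of finite presentations of hyperbolic groups $G_n$ such that:
\begin{enumerate}
\item If $n\in\cA$, then $G_n$ is commensurable with $G$.
\item If $n\in\cB$, then $\partial G_n$ is not homeomorphic to $\partial G$.
\item The groups $G_n$ and $G$ are quasi-isometric if and only if their boundaries are homeomorphic. The set of $n$ for which they are not quasi-isometric is recursively enumerable.
\item The groups $G$ and $G_n$ are torsion-free, one-ended, and of cohomological dimension $2$. They are undistorted subgroups of one finitely generated right-angled Coxeter group, in which their generators can be computed.
\end{enumerate}
\end{thmi}

Thus every relation which follows from commensurability, and which implies that the boundaries are homeomorphic, is undecidable. A quasi-isometric rigidity theorem for a group usually takes the form of a list of the groups quasi-isometric to it. For the group $G$ there can be no effective list.

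\begin{cori}[A quasi-isometry class which cannot be listed]\label{cori:list}
There is a hyperbolic group $G$ such that the set of finite presentations of groups quasi-isometric to $G$ is not recursively enumerable.
\end{cori}

Our examples are subgroups of a right-angled Coxeter group. We do not settle the quasi-isometry problem for right-angled Coxeter groups themselves; see Question~\ref{q:racg}.

\subsection*{Graphs and boundaries}
Let a hyperbolic group $H$ act freely and cocompactly on a graph $\Delta$ whose edges carry integer weights. We replace each edge of weight $k$ by $k$ copies of a fixed finite graph, call the result $\widehat\Delta$, and form the semidirect product
\[
G(\Delta,H)=W_{\widehat\Delta}\rtimes H,
\]
where $W_{\widehat\Delta}$ is the right-angled Coxeter group on the infinite graph $\widehat\Delta$. For pairs $(\Delta,H)$ which are \emph{admissible} (Definition~\ref{defn:admissible}), the large-scale geometry of this group records exactly the isomorphism type of $\Delta$.

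\begin{thmi}[The boundary determines the graph; Theorem~\ref{thm:rigidity}]\label{thmi:rigidity}
Let $(\Delta,H)$ and $(\Delta',H')$ be admissible. Then $G(\Delta,H)$ and $G(\Delta',H')$ are hyperbolic. They are quasi-isometric if and only if their boundaries are homeomorphic, and this happens if and only if the weighted graphs $\Delta$ and $\Delta'$ are isomorphic.
\end{thmi}

The group $G(\Delta,H)$ is a graph-wreath product~\cite{KrM}, and the passage from isomorphic graphs to quasi-isometric groups is familiar from lamplighter groups. The content of the theorem is the converse. Its proof adapts the idea, used by Cashen--Macura~\cite{CMac} for line patterns in free groups, of finding the edges of a tree among the small cuts of a boundary. Boundaries which determine a combinatorial structure appear earlier in the work of Kapovich--Kleiner~\cite{KK}.

\subsection*{Linear systems}
It remains to produce graphs whose isomorphism cannot be decided. We construct one translation-invariant system of linear equations over $\F$, on a product of three free groups, together with a sequence of periodic right-hand sides. The $n$th system has a periodic solution when $n\in\cA$ and no solution when $n\in\cB$. This is a linear analogue of the theorem of Gurevich--Koryakov~\cite{GK} on tilings. The Rips construction~\cite{Rips} moves the system to a hyperbolic group, and a version of the graphs of Cai--F\"urer--Immerman~\cite{CFI} turns its solutions into graph isomorphisms. The closest precedent we know for this step is the work of de la Salle--Tessera~\cite{dlST}. They use cohomology with $\F$ coefficients, and subgroups of products of free groups, to build vertex-transitive graphs which agree on large balls without being isomorphic.

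\subsection*{Outline}
Section~\ref{sec:prelim} collects facts about Coxeter groups and boundaries. Section~\ref{sec:rigidity} contains the proof of Theorem~\ref{thmi:rigidity}. The linear system is constructed in Section~\ref{sec:linear}, which does not depend on Section~\ref{sec:rigidity}. The two are combined in Section~\ref{sec:undecidable} to prove Theorems~\ref{thmi:main} and~\ref{thmi:sequence} and Corollary~\ref{cori:list}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background on Coxeter groups}
Let $\Gamma$ be a simplicial graph, possibly infinite. The \emph{right-angled Coxeter group} $W_\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations that each generator has order two and that adjacent generators commute. If $\Gamma'$ is an induced subgraph, then $W_{\Gamma'}$ is a subgroup of $W_\Gamma$, and killing the other generators defines a retraction onto it. Automorphisms of $\Gamma$ induce automorphisms of $W_\Gamma$.

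We need one particular finite graph. Let $\Theta$ be the point-line incidence graph of the projective plane over $\mathbb F_3$. Let $\theta_0$ be the point $[1:0:0]$ and $\theta_1$ the line $x_0=0$. These vertices are at distance $3$ in $\Theta$, and the standard polarity is an automorphism of $\Theta$ exchanging them.

\begin{lem}\label{lem:marker}
The group $W_\Theta$ is hyperbolic, and its boundary is a Menger curve. The infinite dihedral subgroup $D=\langle\theta_0,\theta_1\rangle$ is the full stabilizer of its limit set, and distinct cosets of $D$ have disjoint limit sets.
\end{lem}

\begin{proof}
A finite graph of girth at least $5$ defines a hyperbolic group~\cite{Mou}. If the graph is also non-planar and cannot be disconnected by deleting at most three vertices, then the boundary is a Menger curve~\cite{DKS}. The graph $\Theta$ is $4$-regular of girth $6$, hence non-planar. It is connected and edge-transitive, hence $4$-connected~\cite{Wat}.

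The elements of $D$ are the vertices of a geodesic line in the Davis complex, a CAT(0) square complex with vertex links $\Theta$. This line bounds no flat strip, since $\theta_0$ and $\theta_1$ have no common neighbor. An element preserving its endpoints therefore preserves the line, and so lies in $D$. The last assertion follows because two infinite-order elements of a hyperbolic group which share one fixed point at infinity share both.
\end{proof}

\subsection{Background on boundaries and splittings}

\begin{defn}[Block]
A \emph{block} is a compact connected metrizable space, with more than one point, which stays connected when any one or two points are removed.
\end{defn}

Blocks are infinite, and the Menger curve is a block. Further examples come from the following theorem.

\begin{thm}[Bowditch~\cite{Bow}, Swarup~\cite{Swa}]\label{thm:bowditch}
Let $H$ be a one-ended hyperbolic group which is not virtually a surface group and does not split over a two-ended subgroup. Then $\partial H$ is connected and locally connected, and has no local cut point. In particular it is a block.
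\end{thm}

We will also use a special case of the combination theorem.

\begin{thm}[Bestvina--Feighn~\cite{BF}, Kharlampovich--Myasnikov~\cite{KhM}]\label{thm:combination}
Let $D$ be a two-ended subgroup of each of the hyperbolic groups $K_1$ and $K_2$. If $D\cap gDg^{-1}$ is finite for all $g\in K_2-D$, then $K_1*_DK_2$ is hyperbolic.
\end{thm}

Now let $G$ be a hyperbolic group which is the fundamental group of a finite graph of finitely presented groups with two-ended edge groups, and let $T$ be the Bass--Serre tree. The vertex groups are quasiconvex~\cite[\S1]{Bow}. For a vertex or edge $v$ of $T$, let $\Lambda_v\subset\partial G$ be the limit set of its stabilizer. The midpoint of an edge divides $T$ into two closed \emph{half-trees}. The next lemma is standard, and we include the proof to have it in the form we need.

\begin{lem}\label{lem:halves}
There is an inclusion-preserving assignment of a closed set $\Lambda(T^+)\subset\partial G$ to each half-tree $T^+$ such that:
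\begin{enumerate}
\item If $T^+,T^-$ are the half-trees of an edge $e$, then $\Lambda(T^+)\cup\Lambda(T^-)=\partial G$ and $\Lambda(T^+)\cap\Lambda(T^-)=\Lambda_e$.
\item If $v$ is a vertex of $T^+$, then $\Lambda_v\subset\Lambda(T^+)$. Moreover $\Lambda_v=\bigcap\Lambda(T^+)$, where $T^+$ ranges over the half-trees containing $v$ which belong to edges at $v$.
\item Every block contained in $\partial G$ lies in $\Lambda_v$ for some vertex $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Realize the graph of groups by a graph of finite complexes. Its universal cover $X$ is hyperbolic and has an equivariant Lipschitz map to $T$. The preimage $X_e$ of the midpoint of an edge $e$ is cocompact under a two-ended group, so the sets $X_e$ are uniformly quasiconvex. A path can leave the preimage $X^+$ of a half-tree $T^+$ only through the corresponding $X_e$, so the sets $X^+$ are uniformly quasiconvex too. Let $\Lambda(T^+)$ be the limit set of $X^+$. There is a constant $C$, independent of $T^+$, such that geodesics with endpoints in $X^+\cup\Lambda(T^+)$ stay within $C$ of $X^+$.

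A ray from $X_e$ to a point of $\Lambda(T^+)\cap\Lambda(T^-)$ stays within $C$ of both $X^+$ and $X^-$, and hence of $X_e$. This gives~(1). For~(2), let $X_v$ be the intersection of the sets $X^+$ for the half-trees listed there. The stabilizer of $v$ acts cocompactly on $X_v$, so $X_v$ has limit set $\Lambda_v$. A ray from $X_v$ to a point of $\bigcap\Lambda(T^+)$ stays within $C$ of each of these sets $X^+$, and hence of $X_v$.

Let $Z$ be a block. For each edge $e$ the set $Z-\Lambda_e$ is nonempty and connected. By~(1), exactly one half-tree $T^+$ of $e$ satisfies $Z\subset\Lambda(T^+)$; direct $e$ towards it. Fix a point $x$ on a geodesic joining two points of $Z$. Each chosen $X^+$ comes within $C$ of $x$, so all the chosen half-trees meet one bounded subset of $T$. Hence $T$ contains no infinite directed ray, and some vertex $v$ has no outgoing edge. By~(2), $Z\subset\Lambda_v$.
\end{proof}

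\section{Recovering a graph from a boundary}\label{sec:rigidity}

A \emph{weighted graph} is a simplicial graph in which each edge is labelled by an integer $k\geq2$, its \emph{weight}. Isomorphisms and group actions are required to preserve weights.

\begin{defn}[Admissible pair]\label{defn:admissible}
An \emph{admissible pair} $(\Delta,H)$ consists of a connected, locally finite weighted graph $\Delta$ and a group $H$ acting on it, such that:
\begin{enumerate}
\item $H$ is torsion-free and hyperbolic, and $\partial H$ is a block.
\item $H$ acts freely on the vertices of $\Delta$, with finitely many orbits.
\item The edges of weight $2$ form a forest, and every vertex of $\Delta$ lies on exactly four of them.
\end{enumerate}
\end{defn}

Since $H$ is torsion-free, it inverts no edge, and so we can orient the edges of $\Delta$ invariantly.

\begin{defn}[The group of an admissible pair]
Let $\widehat\Delta$ be the graph obtained from $\Delta$ by deleting each edge, say of weight $k$, and gluing in $k$ copies of $\Theta$ in its place. In each copy, $\theta_0$ is identified with the initial vertex of the edge and $\theta_1$ with the terminal vertex. The group $H$ acts freely on $\widehat\Delta$, and we set
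\[
G(\Delta,H)=W_{\widehat\Delta}\rtimes H.
\]
\end{defn}

The polarity of $\Theta$ shows that $\widehat\Delta$ does not depend on the orientation, up to equivariant isomorphism. The goal of this section is:

\begin{thm}\label{thm:rigidity}
Let $(\Delta,H)$ and $(\Delta',H')$ be admissible pairs. Then $G=G(\Delta,H)$ and $G'=G(\Delta',H')$ are one-ended hyperbolic groups, and the following are equivalent:
\begin{enumerate}[(i)]
\item The weighted graphs $\Delta$ and $\Delta'$ are isomorphic.
\item $G$ and $G'$ act properly and cocompactly on the same connected, locally finite graph.
\item $G$ and $G'$ are quasi-isometric.
\item $\partial G$ and $\partial G'$ are homeomorphic.
\end{enumerate}
If $H$ and $H'$ have a common finite-index subgroup for which some isomorphism $\Delta\to\Delta'$ is equivariant, then $G$ and $G'$ are commensurable.
\end{thm}

\subsection{The splitting}\label{subsec:splitting}
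Fix an admissible pair $(\Delta,H)$ and write $G=G(\Delta,H)$. The vertex set $V$ of $\Delta$ spans no edges in $\widehat\Delta$, so $W_V$ is a free product of groups of order two. Put $A=W_V\rtimes H$.

As $H$ acts freely, $A$ is the free product of $H$ with one group of order two for each $H$-orbit in $V$. In particular $A$ is hyperbolic. In the same way, $G$ has a finite presentation obtained from one for $H$ by adding an involution for each orbit of vertices of $\widehat\Delta$ and a commutation relation for each orbit of edges.

Choose one edge from each $H$-orbit of edges of $\Delta$. The presentation exhibits $G$ as the fundamental group of a finite tree of groups with three kinds of vertices:
\begin{itemize}
\item one \emph{central} vertex, with group $A$;
\item for each chosen edge $xy$, a \emph{dihedral} vertex with group $\langle x,y\rangle$, adjacent to the central vertex;
\item for each chosen edge $xy$ of weight $k$, a further $k$ \emph{marker} vertices with group $W_\Theta$, adjacent to the dihedral vertex of $xy$.
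\end{itemize}
Each edge group is the group of the incident dihedral vertex, and is identified with $\langle\theta_0,\theta_1\rangle$ at a marker vertex. Adding the marker groups to $A$ one at a time, we see from Lemma~\ref{lem:marker} and Theorem~\ref{thm:combination} that $G$ is hyperbolic.

Let $T$ be the Bass--Serre tree, with its vertices named in the same way. A dihedral vertex of $T$ has one central neighbor and $k\geq2$ marker neighbors. We call $k$ its weight.

\subsection{Sheets, bridges, and lines}
We first study the boundary of $A$. Let $Y$ be the graph with vertex set $W_V\times V$ and two kinds of edges. For each $w\in W_V$, the set $\{w\}\times V$ spans a copy of $\Delta$, called a \emph{sheet}. In addition, each vertex $(w,x)$ is joined to $(wx,x)$ by an edge called a \emph{bridge}. The graph $Y$ is connected and locally finite. The group $A$ acts on it by
\begin{equation}\label{eq:action}
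wh\cdot(w',x)=(w\,hw'h^{-1},\,h\cdot x),
\end{equation}
freely on the vertices and with finitely many orbits. We may therefore identify $\partial A$ with $\partial Y$.

Collapsing each sheet to a point gives the Cayley tree of $W_V$. Hence sheets are convex, and each bridge separates $Y$ and divides $\partial Y$ into two nonempty clopen sets, its \emph{sides}. Each sheet is quasi-isometric to $H$, so it is one-ended and its limit set is a block.

For an edge $xy$ of $\Delta$ and $w\in W_V$, the vertices in $w\langle x,y\rangle\times\{x,y\}$ span a bi-infinite geodesic, in which bridges alternate with edges of sheets. We call it a \emph{line}, and give it the weight of $xy$. Each edge of a sheet lies on exactly one line. The line with $w=1$ has stabilizer $\langle x,y\rangle$ in $A$. Thus the lines correspond to the dihedral neighbors $d$ of the central vertex of $T$ fixed by $A$, in such a way that the line corresponding to $d$ has the weight of $d$ and has endpoints $\Lambda_d$.

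\begin{lem}\label{lem:sheets}
The limit sets of the sheets and of the lines are pairwise disjoint. Every connected subset of $\partial Y$ with more than one point lies in the limit set of a sheet.
\end{lem}

\begin{proof}
Two sheets are separated by a bridge, and so are a sheet and an endpoint of a line. Two lines with a common endpoint cross the same bridges from some point on. They then coincide, because two consecutive bridges determine a line.

A connected subset of $\partial Y$ lies in one side of each bridge. A geodesic joining two of its points therefore crosses no bridge, and so lies in a sheet. The limit sets of sheets being disjoint, this sheet is the same for all pairs of points.
\end{proof}

Say that a subset of $\partial Y$ \emph{splits} a line if it contains exactly one of its endpoints. The next lemma is the reason for condition~(3) of Definition~\ref{defn:admissible}.

\begin{lem}[Small cuts]\label{lem:cuts}
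Let $O$ be a nonempty, proper, clopen subset of $\partial Y$. Then $O$ splits at least four lines of weight $2$. It splits exactly four if and only if it is a side of a bridge.
\end{lem}

\begin{proof}
Extend the indicator function of $O$ to a continuous function $\phi$ from the compact space $Y^{(0)}\cup\partial Y$ to $\F$. This is possible because disjoint neighborhoods of $O$ and $\partial Y-O$ omit only finitely many vertices. By continuity, $\phi$ changes value across only finitely many edges. So $\phi$ is constant on all but finitely many sheets. On each remaining sheet it is constant outside a finite set, since sheets are one-ended. After changing finitely many values, we may assume that $\phi$ is constant on every sheet.

Let $B$ be the set of bridges across which $\phi$ changes value. It is finite and nonempty, and $O$ splits a line exactly when that line contains an odd number of elements of $B$.

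Let $I$ be the bipartite incidence graph between bridges and lines of weight $2$. We claim that $I$ is a forest. The union $Y_2$ of all bridges and all sheet edges of weight $2$ is a forest, because it meets each sheet in a forest and bridges separate. An embedded cycle in $I$ would give a closed path in $Y_2$ made of segments of distinct lines, each joining the midpoints of two different bridges. Such a segment contains a sheet edge, and this edge lies on no other line. The closed path would traverse that edge exactly once, which is impossible in a forest.

Now consider the finite subforest of $I$ spanned by $B$ and its neighbors. Each element of $B$ has degree $4$ in it, so it has at least $2|B|+2$ leaves. A leaf is a line containing exactly one element of $B$, and is therefore split by $O$. Hence $O$ splits at least four lines of weight $2$, and at least six unless $|B|=1$. If $|B|=1$, then $O$ is a side. Conversely, a side of a bridge splits just the lines through that bridge, and exactly four of these have weight $2$.
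\end{proof}

\begin{lem}\label{lem:recover}
Let $Y'$ be built in the same way from an admissible pair $(\Delta',H')$. Suppose that a homeomorphism $\psi\colon\partial Y\to\partial Y'$ induces a weight-preserving bijection between the endpoint pairs of lines. Then $\Delta\cong\Delta'$.
\end{lem}

\begin{proof}
Fix a sheet of $Y$, with limit set $Z$. For $x\in V$, consider the bridge attached to this sheet at $x$, and let $O_x$ be its side disjoint from $Z$. The sets $O_x$ are pairwise disjoint, and every side disjoint from $Z$ lies in one of them. So they are precisely the maximal sides disjoint from $Z$. Distinct vertices $x,y$ span an edge of weight $k$ in $\Delta$ if and only if some line of weight $k$ has one endpoint in $O_x$ and the other in $O_y$.

By Lemma~\ref{lem:sheets}, the limit sets of sheets are the components of $\partial Y$ with more than one point, so $\psi(Z)$ is the limit set of a sheet of $Y'$. By Lemma~\ref{lem:cuts}, $\psi$ induces a bijection between the sides in $\partial Y$ and those in $\partial Y'$. It therefore carries the above description of $\Delta$ to the corresponding description of $\Delta'$.
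\end{proof}

\subsection{The boundary of the whole group}
We now locate $\partial Y$ and its lines inside $\partial G$, using only the topology of $\partial G$.

\begin{lem}\label{lem:intersections}
Let $u,v$ be distinct vertices of $T$. If both lie within distance $1$ of the same dihedral vertex $d$, then $\Lambda_u\cap\Lambda_v=\Lambda_d$. Otherwise $\Lambda_u\cap\Lambda_v=\emptyset$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:halves}, the intersection lies in $\Lambda_e$ for every edge $e$ between $u$ and $v$. This gives the first assertion. In the other case, the path from $u$ to $v$ has an interior vertex which is central or a marker. Distinct edges at such a vertex have disjoint limit sets, by Lemmas~\ref{lem:sheets} and~\ref{lem:marker}.
\end{proof}

\begin{lem}\label{lem:connected}
The space $\partial G$ is connected, so $G$ is one-ended.
\end{lem}

\begin{proof}
Let $\phi\colon\partial G\to\F$ be continuous. It is constant on the limit set of each marker vertex, and hence on that of each dihedral vertex. By Lemma~\ref{lem:cuts} it is then constant on the limit set of each central vertex. Adjacent vertices have intersecting limit sets, so $\phi$ is constant on $\bigcup_v\Lambda_v$. This set is nonempty and $G$-invariant, and hence dense.
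\end{proof}

\begin{lem}\label{lem:component}
Let $e$ join a dihedral vertex $d$ to a marker vertex $m$, and let $T^+$ be the half-tree of $e$ containing $m$. Then $\Lambda(T^+)-\Lambda_d$ is the component of $\partial G-\Lambda_d$ containing $\Lambda_m-\Lambda_d$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:halves}(1), the set $U=\Lambda(T^+)-\Lambda_d$ is clopen in $\partial G-\Lambda_d$. It contains the connected set $\Lambda_m-\Lambda_d$. It thus suffices to show that a clopen subset $O$ of $U$ which misses $\Lambda_m$ is empty.

Let $e'\neq e$ be an edge at $m$, and let $T'$ be its half-tree not containing $m$. Then $\Lambda(T')\cap\Lambda_d\subset\Lambda_{e'}\cap\Lambda_e=\emptyset$, so $\Lambda(T')$ is a compact subset of $U$. Hence $O\cap\Lambda(T')$ is closed in $\partial G$. It is also open, since it equals $O\cap(\Lambda(T')-\Lambda_{e'})$. By Lemma~\ref{lem:connected} it is empty. By Lemma~\ref{lem:halves}(2), the sets $\Lambda(T')$ cover $O$, so $O$ is empty.
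\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
We have seen that $G$ and $G'$ are hyperbolic and one-ended.

\textbf{From graphs to groups.} Let $X(\Delta)$ be the graph with vertex set $W_{\widehat\Delta}\times\widehat\Delta^{(0)}$ in which $(w,x)$ is joined to $(wx,x)$, and to $(w,y)$ for each neighbor $y$ of $x$ in $\widehat\Delta$. It is connected and locally finite, and its isomorphism type depends only on that of $\Delta$. Formula~\eqref{eq:action} defines a proper cocompact action of $G$ on it. So (i) implies (ii). The implications from (ii) to (iii) and from (iii) to (iv) are standard.

An isomorphism $\Delta\to\Delta'$ which is equivariant for a common finite-index subgroup $H''$ induces an isomorphism $G(\Delta,H'')\to G(\Delta',H'')$. These groups have finite index in $G$ and $G'$, which proves the last assertion of the theorem. It remains to show that (iv) implies (i).

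\textbf{Finding the dihedral vertices.} Consider the family of blocks in $\partial G$ consisting of the sets $\Lambda_m$, for marker vertices $m$, and the $G$-translates of the limit sets of sheets. Call these \emph{marker blocks} and \emph{sheet blocks}. By Lemmas~\ref{lem:halves}(3) and~\ref{lem:sheets}, every block in $\partial G$ lies in a member of this family. By Lemmas~\ref{lem:sheets} and~\ref{lem:intersections}, two distinct members meet only if they are the blocks of marker vertices adjacent to one dihedral vertex $d$, and then they meet in $\Lambda_d$.

It follows that the family consists exactly of the maximal blocks in $\partial G$. The sheet blocks are those which meet no other maximal block. The sets $\Lambda_d$ are the nonempty intersections of two distinct maximal blocks, and the weight of $d$ is the number of maximal blocks containing $\Lambda_d$.

\textbf{Finding the central vertices.} For a dihedral vertex $d$, consider the edge joining $d$ to its central neighbor, and let $T_d$ be the half-tree of this edge not containing $d$. Applying Lemma~\ref{lem:halves} at $d$, together with Lemma~\ref{lem:component}, we see that $\Lambda(T_d)$ is obtained from $\partial G$ by removing those components of $\partial G-\Lambda_d$ which meet a maximal block containing $\Lambda_d$.

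Let $v$ be a central vertex and $Z\subset\Lambda_v$ a sheet block. As $Z$ is infinite, $Z\subset\Lambda(T_d)$ if and only if $v\in T_d$. Lemma~\ref{lem:halves}(2) now gives
\[
\Lambda_v=\bigcap\{\Lambda(T_d): d\text{ dihedral},\ Z\subset\Lambda(T_d)\}.
\]
By Lemma~\ref{lem:intersections}, $\Lambda_d\subset\Lambda_v$ exactly when $d$ is adjacent to $v$.

\textbf{Finding the graph.} All of these descriptions are topological. So a homeomorphism $\partial G\to\partial G'$ carries $\partial Y$ onto the limit set of a central vertex, which we may take to be $\partial Y'$ after composing with an element of $G'$. It also induces a weight-preserving bijection between the endpoint pairs of lines of $Y$ and those of $Y'$. By Lemma~\ref{lem:recover}, $\Delta\cong\Delta'$.
\end{proof}

\section{Linear systems on groups}\label{sec:linear}

\begin{defn}[Linear system]
A \emph{linear system} on a group $K$ consists of a finite-dimensional $\F$-vector space $E$, a finite subset $S\subset K$, a subspace $P_0$ of $E^S$, and a coset $P_1\neq P_0$ of $P_0$. For $f\colon K\to E$ and $g\in K$, define $f^g\in E^S$ by $f^g(s)=f(gs)$. Given $c\colon K\to\F$, we call $f$ a \emph{$c$-solution} if
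\[
f^g\in P_{c(g)}\qquad\text{for all }g\in K.
\]
\end{defn}

A function on $K$ is \emph{periodic} if it factors through a homomorphism to a finite group. A sequence of periodic functions is \emph{computable} if one can compute such a homomorphism, and the function on its target, for each term of the sequence.

\subsection{Products of free groups}

\begin{prop}\label{prop:machine}
There are a free group $F$ of finite rank at least two, a linear system on $Q=F\times F\times F$, and a computable sequence of nonzero periodic functions $c_n\colon Q\to\F$ such that:
\begin{enumerate}
\item If $n\in\cA$, there is a periodic $c_n$-solution.
\item If $n\in\cB$, there is no $c_n$-solution.
\item The set of $n$ for which there is no $c_n$-solution is recursively enumerable.
\end{enumerate}
\end{prop}

The point of the proof is to store the configurations of a Turing machine as monomials of the Magnus expansion. A finite computation then involves finitely many Magnus coefficients, and these are periodic functions on $Q$.

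\begin{proof}
\textbf{The machine.} Take a deterministic Turing machine which, on input $n$, halts in a state $q_{\mathrm{yes}}$ if $n\in\cA$ and in a different state $q_{\mathrm{no}}$ if $n\in\cB$. We may assume that no instruction leaves either of these states, and that none enters the initial state $q_0$.

We run it on three stacks over a finite alphabet $\Sigma$. The first stack holds the tape to the left of the head. The second holds the rest of the tape, reversed. Each of these has an end symbol at the bottom. The third stack records the history of the computation, as in~\cite{Ben}.

Formally, let $\cM=\Sigma^*\times\Sigma^*\times\Sigma^*$, a product of free monoids. A \emph{configuration} is any pair $(q,w)$ with $q$ a state and $w\in\cM$. An \emph{instruction} has the form $(q,u)\to(q',v)$ with $u,v\in\cM$, and takes $(q,wu)$ to $(q',wv)$ for every $w\in\cM$. In each of our finitely many instructions, $u$ consists of one letter for each of the first two stacks and the empty word for the third. There is at most one instruction for each $(q,u)$. The third component of $v$ is a single letter which names the instruction.

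Thus at most one instruction applies to any configuration. Also, a configuration arises in at most one way by applying an instruction, and in no way if its state is $q_0$. Let $(q_0,w_n)$ be the initial configuration for input $n$, and $\cR_n$ the set of configurations in the resulting run. For every instruction $(q,u)\to(q',v)$ and every $w\in\cM$, we then have
\begin{equation}\label{eq:run}
(q,wu)\in\cR_n\iff(q',wv)\in\cR_n.
\end{equation}

\textbf{The equations.} Let $F$ be the free group on $\Sigma$. For $\sigma\in\Sigma$ and $1\leq i\leq3$, write $\sigma_i$ for the corresponding generator of the $i$th factor of $\cM$, and $t_{\sigma,i}$ for that of the $i$th factor of $Q$. Let $\F[[\cM]]$ be the algebra of formal series on $\cM$. The Magnus expansion is the algebra homomorphism
\[
\mu\colon\F[Q]\to\F[[\cM]],\qquad\mu(t_{\sigma,i})=1+\sigma_i.
\]
Let $\mu_w(r)$ be the coefficient of $w\in\cM$ in $\mu(r)$. The restriction of $\mu_w$ to $Q$ is periodic: it factors through the group of units of the finite algebra obtained by discarding all monomials of total length greater than that of $w$. Let $\nu\colon\cM\to\F[Q]$ be the multiplicative map with $\nu(1)=1$ and $\nu(\sigma_i)=1+t_{\sigma,i}$. Then $\mu(\nu(w))=w$.

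Our system has one unknown function $f_q\colon Q\to\F$ for each state $q$. We extend functions on $Q$ linearly to $\F[Q]$, and impose, for all $g\in Q$, the equations
\begin{gather}
f_q(g\,\nu(u))=f_{q'}(g\,\nu(v))\quad\text{for each instruction }(q,u)\to(q',v),\label{eq:step}\\
f_{q_0}(g)=c(g),\qquad f_{q_{\mathrm{no}}}(g)=0.\label{eq:ends}
\end{gather}
Write $f=(f_q)_q$. For a suitable finite set $S\subset Q$, the equations say that $f^g\in P_{c(g)}$, where $P_0$ is a subspace and $P_1$ is either empty or a coset of $P_0$ other than $P_0$.

Put $c_n=\mu_{w_n}$. These functions form a computable sequence, and they are nonzero since $c_n(\nu(w_n))=1$. As $\cA$ is nonempty, assertion~(1) will show that $P_1$ is nonempty.

\textbf{Accepted inputs.} Let $n\in\cA$. Then $\cR_n$ is finite, so the functions
\[
f_q=\sum_{w\,:\,(q,w)\in\cR_n}\mu_w
\]
are periodic. They satisfy~\eqref{eq:ends} with $c=c_n$, because the run visits $q_0$ only at the start and never visits $q_{\mathrm{no}}$. Since $\mu(g\,\nu(u))=\mu(g)u$ and $\cM$ is cancellative,
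\[
f_q(g\,\nu(u))=\sum_{w\,:\,(q,wu)\in\cR_n}\mu_w(g).
\]
The same formula holds for $(q',v)$, so~\eqref{eq:step} follows from~\eqref{eq:run}. This proves~(1).

\textbf{Rejected inputs.} Let $n\in\cB$, and suppose that $f$ is a $c_n$-solution. By linearity, \eqref{eq:step} and~\eqref{eq:ends} hold with $g$ replaced by any element of $\F[Q]$. Taking this element to be $\nu(w)$ in~\eqref{eq:step} gives $f_q(\nu(wu))=f_{q'}(\nu(wv))$. So $f_q(\nu(w))$ has the same value for all $(q,w)\in\cR_n$. By~\eqref{eq:ends}, this value is $1$ at the first configuration of the run and $0$ at the last. This contradiction proves~(2).

\textbf{Enumeration.} By compactness, there is no $c_n$-solution if and only if the equations indexed by some finite set of elements $g\in Q$ are inconsistent. Each finite set can be tested, since $Q$ has solvable word problem. This proves~(3).
\end{proof}

\subsection{Passing to a hyperbolic group}\label{subsec:rips}
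By the theorem of Rips~\cite{Rips}, there is an exact sequence
\[
1\to N\to H\to Q\to1
\]
in which $N$ is finitely generated and $H$ is a torsion-free group with a finite $C'(1/6)$ presentation. In particular $H$ is hyperbolic, of cohomological dimension at most $2$. We keep this notation for the rest of the paper.

\begin{lem}\label{lem:rips}
The group $N$ contains a free subgroup $\langle a,b\rangle$ of rank two, and $\partial H$ is a block.
\end{lem}

\begin{proof}
Since $Q$ is not hyperbolic, $N$ is nontrivial, and hence infinite. An infinite normal subgroup of a non-elementary hyperbolic group contains a free group of rank two.

Suppose that $H$ splits over a trivial or infinite cyclic subgroup. Then $H$ acts minimally on a nontrivial tree with cyclic edge stabilizers. If $N$ fixed a point, it would fix the whole tree by normality, and so would be cyclic. Thus $N$ has no fixed point. Being finitely generated, it has a unique minimal invariant subtree, on which it acts with finitely many orbits of edges. By normality this is the whole tree. The image in $Q$ of an edge stabilizer therefore has finite index, which is absurd.

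Hence $H$ has no such splitting. It is thus one-ended by Stallings' theorem, and is not a surface group. Being torsion-free, it is not virtually a surface group either. Theorem~\ref{thm:bowditch} applies.
\end{proof}

We regard functions on $Q$ as functions on $H$. Transfer equations~\eqref{eq:step} and~\eqref{eq:ends} to $H$ by replacing each element of $S$ by a lift, and add the equations $f(gz)=f(g)$ for $z$ in a finite generating set of $N$. For any $c\colon Q\to\F$, the $c$-solutions of the new equations are exactly the pullbacks of the $c$-solutions on $Q$. In particular, there is a solution for some nonzero $c$, so the new equations define a linear system on $H$. From now on $(E,S,P_0,P_1)$ denotes this system. By adjoining coordinates on which no condition is imposed, we may assume that $S$ generates $H$.

\section{Undecidability}\label{sec:undecidable}

\subsection{Graphs from linear systems}

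\begin{defn}[The graphs $\Delta_*$ and $\Delta_c$]
The weighted graph $\Delta_*$ has three kinds of vertices: \emph{hubs} $(g,\circ)$, \emph{values} $(g,v)$, and \emph{patterns} $(g,p)$. Here $g\in H$, $v\in E$, and $p\in P_0\cup P_1$. Its edges join:
\begin{itemize}
\item each vertex $(g,x)$ to $(ga,x)$ and to $(gb,x)$, with weight $2$;
\item each hub $(g,\circ)$ to each value $(g,v)$, with weight $3$;
\item each hub $(g,\circ)$ to each pattern $(g,p)$, with weight $4$;
\item each pattern $(g,p)$ to the value $(gs,p(s))$, for each $s\in S$, with weight $5$.
\end{itemize}
For $c\colon Q\to\F$, let $\Delta_c$ be the subgraph induced by all hubs, all values, and the patterns $(g,p)$ with $p\in P_{c(g)}$. We write $\Delta_0$ when $c$ is identically zero.
\end{defn}

The group $H$ acts on $\Delta_*$ by left multiplication in the first coordinate. If $H'\leq H$ leaves $c$ invariant under left translation, then $H'$ preserves $\Delta_c$.

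\begin{lem}\label{lem:admissible}
The pair $(\Delta_*,H)$ is admissible. So is $(\Delta_c,H')$, for any finite-index subgroup $H'\leq H$ leaving $c$ invariant.
\end{lem}

\begin{proof}
The graphs are simplicial and locally finite, and the actions on vertices are free with finitely many orbits. Every vertex is adjacent to a hub. Since $P_0$ and $P_1$ are nonempty, the hubs $(g,\circ)$ and $(gs,\circ)$ are joined by a path through a pattern and a value, for each $s\in S$. As $S$ generates $H$, the graphs are connected.

Because $a,b\in N$, we have $c(ga)=c(gb)=c(g)$. So in either graph the edges of weight $2$ form disjoint copies of the Cayley tree of $\langle a,b\rangle$, and these copies cover all the vertices. Finally, $\partial H'=\partial H$ is a block by Lemma~\ref{lem:rips}.
\end{proof}

\begin{prop}\label{prop:iso}
Let $c\colon Q\to\F$. The weighted graphs $\Delta_0$ and $\Delta_c$ are isomorphic if and only if there is a $c$-solution. If there is a periodic $c$-solution, then some isomorphism $\Delta_0\to\Delta_c$ is equivariant for a finite-index subgroup of $H$.
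\end{prop}

\begin{proof}
Let $f$ be a $c$-solution. Since $P_0+f^g=P_{c(g)}$, the formulas
\[
(g,\circ)\mapsto(g,\circ),\qquad(g,v)\mapsto(g,v+f(g)),\qquad(g,p)\mapsto(g,p+f^g)
\]
define a bijection from the vertices of $\Delta_0$ to those of $\Delta_c$. It matches up the edges of weights $3$ and $4$. It matches up those of weight $5$, because $(p+f^g)(s)=p(s)+f(gs)$. It also matches up those of weight $2$: the function $f$ factors through $Q$, so $f(g)$ and $f^g$ do not change when $g$ is replaced by $ga$ or $gb$. This isomorphism commutes with every element of $H$ which leaves $f$ invariant. If $f$ is periodic, those elements form a subgroup of finite index.

For the converse, note that the kind of a vertex can be read from the weights. A hub meets edges of both weights $3$ and $4$. Of these two weights, a value meets only $3$ and a pattern only $4$. Call a set $\Omega$ of values and patterns a \emph{section} if:
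\begin{itemize}
\item each hub is adjacent to exactly one value in $\Omega$ and exactly one pattern in $\Omega$;
\item each value adjacent to a pattern in $\Omega$ lies in $\Omega$.
\end{itemize}
Isomorphisms carry sections to sections. The zero values and zero patterns form a section of $\Delta_0$. So if $\Delta_c\cong\Delta_0$, then $\Delta_c$ has a section $\Omega$. Let $(g,f(g))$ be the value and $(g,p_g)$ the pattern in $\Omega$ adjacent to the hub $(g,\circ)$. The second condition says that $p_g(s)=f(gs)$ for all $s\in S$. Thus $f^g=p_g\in P_{c(g)}$, and $f$ is a $c$-solution.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmi:sequence}]
Let $c_n$ be as in Proposition~\ref{prop:machine}. Let $H_n\leq H$ be the kernel of the computed homomorphism to a finite group through which $c_n$ factors. Set
\[
K=G(\Delta_0,H),\qquad K_n=G(\Delta_{c_n},H_n),\qquad K_*=G(\Delta_*,H).
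\]
By Lemma~\ref{lem:admissible} and Theorem~\ref{thm:rigidity}, these are one-ended hyperbolic groups.

From $n$ we can compute coset representatives for $H_n$ and, by the Reidemeister--Schreier procedure, a presentation of $H_n$. We can then list representatives for the $H_n$-orbits of vertices and edges of $\widehat\Delta_{c_n}$, and write the ends of each listed edge as $H_n$-translates of listed vertices. This yields the presentation of $K_n$ described in Section~\ref{subsec:splitting}.

\textbf{Assertions (1)--(3) for $K$ and $K_n$.} By Theorem~\ref{thm:rigidity} and Proposition~\ref{prop:iso}, the following are equivalent: $K_n$ is quasi-isometric to $K$; their boundaries are homeomorphic; there is a $c_n$-solution. The same two results show that $K_n$ and $K$ are commensurable if there is a periodic $c_n$-solution. Proposition~\ref{prop:machine} now gives (1)--(3). These assertions are unaffected by passing to finite-index subgroups, which we do next.

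\textbf{Assertion (4).} The graph $\widehat\Delta_{c_n}$ is an $H_n$-invariant induced subgraph of $\widehat\Delta_*$. So $K_n$ is a retract of the finite-index subgroup $G(\Delta_*,H_n)$ of $K_*$, and is undistorted in $K_*$. Likewise $K$ is a retract of $K_*$.

The $C'(1/6)$ group $H$ and the group $W_\Theta$ are hyperbolic and act geometrically on CAT(0) cube complexes (for $H$, see~\cite{Wise04}). They are therefore virtually compact special~\cite{Agol}. By Wise's hierarchy theorem~\cite{Wise21}, a hyperbolic group which is an amalgam of two virtually compact special groups over a quasiconvex subgroup is again virtually compact special. Applying this to the free products and amalgams of Section~\ref{subsec:splitting} shows that $K_*$ has a compact special subgroup $L$ of finite index.

The group $L$ is torsion-free, and embeds without distortion in a finitely generated right-angled Artin group~\cite{HW}. That group has finite index in a right-angled Coxeter group $W$~\cite{DJ}. Put
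\[
G=K\cap L,\qquad G_n=K_n\cap L.
\]
These are torsion-free, one-ended, undistorted subgroups of $W$. The action of $K_*$ on the finite set $K_*/L$ and the embedding of $L$ in $W$ are fixed finite data. So the Reidemeister--Schreier procedure computes a presentation of $G_n$, along with the images of its generators in $W$.

Finally, $G$ and $G_n$ act on the trees of Section~\ref{subsec:splitting} with cyclic edge stabilizers. Each vertex stabilizer is cyclic, or acts freely on the two-dimensional Davis complex of $W_\Theta$, or is a free product of a free group and subgroups of $H$. Hence $G$ and $G_n$ have cohomological dimension at most $2$. Equality holds because they are one-ended, and so not free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:main}]
Take $G$ and $G_n$ from Theorem~\ref{thmi:sequence}. For each of the three questions, the set of $n$ for which $G'=G_n$ receives the answer yes contains $\cA$ and misses $\cB$. This set is therefore not recursive.
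\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:list}]
The set of $n$ for which $G_n$ is quasi-isometric to $G$ is not recursive. Its complement is recursively enumerable, by Theorem~\ref{thmi:sequence}(3), so the set itself is not. An enumeration of the finite presentations of groups quasi-isometric to $G$ would enumerate it.
\end{proof}

\begin{rmk}[Thick groups]
The groups $G_n\times\mathbb Z$ have linear divergence, and so are thick of order $0$. By the product decomposition theorem of Kapovich--Kleiner--Leeb~\cite{KKL}, $G_n\times\mathbb Z$ is quasi-isometric to $G\times\mathbb Z$ only if $G_n$ is quasi-isometric to $G$. Hence quasi-isometry is also undecidable among the thick undistorted subgroups of the right-angled Coxeter group $W\times D_\infty$.
\end{rmk}

The graph $\widehat\Delta$ is infinite, and $H$ is not a reflection group, so our groups do not come with Coxeter presentations. This leaves open whether the classification begun in~\cite{BHS} can be completed effectively.

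\begin{question}\label{q:racg}
Is there an algorithm which decides, given finite graphs $\Gamma$ and $\Gamma'$, whether $W_\Gamma$ and $W_{\Gamma'}$ are quasi-isometric?
\end{question}

\end{document}
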